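\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\grad}{grad}

\newtheorem{thm}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rmk}{Remark}

\title{Morse homology for the area functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Morse complex for the area functional on a closed manifold of dimension between $3$ and $7$ with a bumpy metric. It is generated by minimal hypersurfaces and computes the homology of every sublevel set of the area. Each nonzero entry of its differential is realized by a possibly broken eternal Brakke flow, obtained from the gradient flow of the Allen-Cahn energy.
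\end{abstract}

\maketitle

\section{Introduction}

In Morse theory, the critical points of a function and the gradient lines between them form a chain complex that computes the homology of the underlying space. This picture has its roots in the work of Smale \cite{Smale}. It was carried to infinite dimensions by Palais \cite{Palais}, Conley-Zehnder \cite{CZ}, Floer \cite{Floer} and Abbondandolo-Majer \cite{AM}, among others. When transversality is not available, Conley's theory of connection matrices \cite{Franzosa} offers a substitute: a differential whose nonzero entries are witnessed by broken gradient lines.\medskip

In this article, we construct such a complex for the \emph{area functional} of a closed connected Riemannian manifold $(M^{n+1},g)$. The critical points are minimal hypersurfaces, and the gradient lines are mean curvature flows. We reach both through the \emph{Allen-Cahn energy}
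\[
E_\e(u)=\frac1h\int_M\Big(\frac\e2|\nabla u|^2+\frac{W(u)}\e\Big),\qquad h=\int_{-1}^1\sqrt{2W},
\]
where $W$ is the standard double-well potential, and through its gradient flow
\begin{equation}\label{PAC}
\partial_tu=\Delta u-\e^{-2}W'(u).\tag{PAC}
\end{equation}

\subsection*{Gradient lines of the area functional}
The critical point side of the theory is well developed. Starting from the work of Almgren and Pitts \cite{Pitts}, min-max methods have led to the Willmore conjecture \cite{MNWillmore}, to infinitely many minimal hypersurfaces \cite{Song}, and, for generic metrics, to minimal hypersurfaces of every Morse index \cite{MNIndex,Zhou}. Marques, Montezuma and Neves \cite{MMN} proved the strong Morse inequalities for the area. These inequalities suggest that there is an underlying complex, but they say nothing about mean curvature flow.

Much less is known about the gradient lines. Choi and Mantoulidis \cite{ChoiM} described the ancient flows that leave an unstable minimal hypersurface. It is harder to say where these flows go, since they may become singular and then continue in more than one way. Chen and Gaspar \cite{CG1} constructed eternal Brakke flows from the Clifford torus to equators of $S^3$. In \cite{CG2} they used a Morse-theoretic argument to connect the corresponding solutions of the Allen-Cahn equation, with both ends prescribed, and Chen \cite{ChenSn} extended these results to the least area Clifford hypersurfaces of $S^{n+1}$. Maga\~no and Smith \cite{MS} found eternal flows of tori in perturbations of the round $S^3$. All these constructions rely on an explicit knowledge of the minimal hypersurfaces involved. In \cite{CG3}, Chen and Gaspar asked when two minimal hypersurfaces of a general manifold can be connected, and gave examples of min-max surfaces that cannot.

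\subsection*{Approximation by phase transitions}
As $\e\downarrow0$, solutions of \eqref{PAC} converge to Brakke flows \cite{Ilmanen,Soner,Tonegawa}, and stationary solutions of bounded index converge to minimal hypersurfaces \cite{HT,Guaraco}. For generic metrics the latter convergence has multiplicity one \cite{ChodoshM,FSS,LLW}. For fixed $\e$, the Morse homology of $E_\e$ was studied by Smith \cite{Smith}. The min-max values of $E_\e$ converge to those of the area by a theorem of Dey \cite{Dey}.\medskip

We now state our result. Let $\cC$ be the space of sets of finite perimeter in $M$ with the $L^1$ topology, let $P$ be the perimeter, and let $\tau\Omega=M\setminus\Omega$. Then $\cZ=\cC/\tau$ is the space of mod $2$ boundaries with the flat topology. All homology is taken with $\Z_2$ coefficients, and we write
\[
H_k^a(\cC)=\varinjlim_{b<a}H_k\big(\{\Omega\in\cC\mid P(\Omega)\le b\}\big),
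\]
and similarly $H_k^a(\cZ)$.

The metric $g$ is \emph{bumpy} if no closed immersed minimal hypersurface has a nontrivial Jacobi field. This is a generic condition \cite{WhiteBumpy}. Let $\cM_k$ be the set of those $\Omega\in\cC$ whose boundary is a smooth closed embedded minimal hypersurface of Morse index $k$, possibly disconnected or empty. We call these sets \emph{generators}. Let $C_k$ be the $\Z_2$-vector space with basis $\cM_k$, and let $C_k^a$ be the span of the generators with $P(\Omega)<a$. The quotient $C/\tau=C/(1+\tau)C$ has one basis element for each minimal hypersurface that bounds.

\begin{mainthm}
Let $(M^{n+1},g)$ be closed, connected and bumpy, with $3\le n+1\le7$. There are linear maps $D\colon C_k\to C_{k-1}$, with $D^2=0$ and $D\tau=\tau D$, which have the following properties.
\begin{enumerate}
\item[(i)] If $\Omega'$ appears in $D\Omega$, then $P(\Omega')<P(\Omega)$ and there is a broken mean curvature flow from $\Omega$ to $\Omega'$.
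\item[(ii)] For all $k$ and $a$ there are isomorphisms, compatible with the inclusions of sublevel sets,
\[
H_k(C^a,D)\cong H_k^a(\cC),\qquad H_k(C^a/\tau,D)\cong H_k^a(\cZ).
\]
In particular, $C$ has the homology of a point and $C/\tau$ has the homology of $\R P^\infty$.
\end{enumerate}
\end{mainthm}

Broken flows are defined in Section \ref{sec:flows}. They consist of eternal integral Brakke flows, ordered by area and linked through stationary integral varifolds. The first flow converges to $\partial\Omega$ as $t\to-\infty$ and the last converges to $\partial\Omega'$ as $t\to+\infty$, both with multiplicity one. We do not prove that the flows are unbroken. In general we also cannot exclude that the intermediate varifolds are singular or infinite in number. Some difficulty of this kind is to be expected, since even the genus can increase along a Brakke flow \cite{HMW,ChenGenus}. The matrix of $D$ may depend on choices, but by (ii) its filtered homology does not.\smallskip

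The proof has three steps. We first reduce $E_\e$ to a Morse-Smale function in finite dimensions, whose gradient lines shadow solutions of \eqref{PAC}. The entries of $D$ count these lines modulo $2$. This takes the place of the Morse perturbation used in \cite{CG2}, and it requires no information on the critical points of high index. We then show that the gradient lines converge to broken flows. Finally, we prove that the sublevel sets of $E_\e$ and of the area have the same homology in the limit $\e\downarrow0$. This last result (Theorem \ref{comparison}) holds for every metric and in every dimension $n+1\ge3$. It extends the theorem of \cite{Dey} from min-max values to all homology classes, and its proof is a short truncation argument.

The multiplicity one property is a cited input. In dimension $3$ it is due to Chodosh and Mantoulidis \cite{ChodoshM}. In dimension $4$ we rely on the preprint \cite{FSS}, and in dimensions $5$ to $7$ on the preprint \cite{LLW}.

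\subsection*{Geometric applications}
The Main Theorem gives a general affirmative answer to the existence question of \cite{CG3}, in the class of broken flows. Let $\omega_k$ be the $k$-width of $(M,g)$.

\begin{coro}\label{cor1}
Let $(M,g)$ be as in the Main Theorem, and let $k\ge1$.
\begin{enumerate}
\item[(i)] There is a broken flow from some $\Omega\in\cM_k$ with $P(\Omega)=\omega_k$ to an element of $\cM_{k-1}$.
\item[(ii)] There is a broken flow that passes successively through generators $\Omega_k,\Omega_{k-1},\dots,\Omega_0$, where $\Omega_j\in\cM_j$ and $P(\Omega_k)\le\omega_k$.
\item[(iii)] Every generator is joined by a broken flow, in one direction or the other, to a generator whose index differs by one.
\end{enumerate}
\end{coro}

In particular, for every $k\ge1$, some minimal hypersurface of index $k$ is the forward limit of a nonstatic eternal flow. On the $3$-sphere, below twice the area of the equator, the breaking is as simple as in finite dimensions. This leads to a connection in the round metric that lies above the one found in \cite{CG1}.

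\begin{coro}\label{cor2}
\begin{enumerate}
\item[(i)] Let $a<8\pi$, and let $g$ be a bumpy metric on $S^3$ sufficiently close to the round one. Then every broken flow of mass at most $a$ is a finite chain of eternal flows between smooth multiplicity one minimal surfaces.
\item[(ii)] In the round $S^3$ there is an eternal integral Brakke flow that converges, with multiplicity one, to an embedded minimal surface of genus at least $2$ as $t\to-\infty$ and to a Clifford torus as $t\to+\infty$.
\end{enumerate}
\end{coro}

\subsection*{Organization}
Section \ref{sec:prelim} defines broken flows and collects the results that we quote. In Section \ref{sec:orbits} we construct the differential and prove the Main Theorem, assuming Theorem \ref{comparison}. That theorem is proved in Section \ref{sec:top}. The corollaries are proved in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

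\subsection{Phase transitions}
Throughout, $n\ge2$. The potential $W$ is smooth and even, and equals $(1-s^2)^2/4$ on $[-2,2]$. We extend it so that $W''$ is bounded and $W'(s)\ge c(s-1)$ for $s\ge1$, where $c>0$. Then $E_\e$ is a coercive $C^2$ functional on $H^1=W^{1,2}(M)$, and its critical points satisfy $|u|\le1$. We write
\[
\mu_{\e,u}=\frac1h\Big(\frac\e2|\nabla u|^2+\frac{W(u)}\e\Big)\,d\mathrm{vol}_g .
\]
Equation \eqref{PAC} is the gradient flow of $E_\e$ for the inner product $\frac\e h\langle\cdot,\cdot\rangle_{L^2}$.

We identify $\Omega\in\cC$ with the function equal to $1$ on $\Omega$ and to $-1$ elsewhere, so that $\tau$ becomes $u\mapsto-u$. Set $X_\e=H^1$ for $\e>0$, and set $X_0=\cC$ and $E_0=P$. We write $\|\cdot\|$ for the $L^1$ norm, and $\vee$, $\wedge$ for the pointwise maximum and minimum. The following facts are standard \cite{Modica,Maggi}.
\begin{enumerate}
\item[($\Gamma$1)] Let $\e_j\ge0$ tend to $0$ and let $u_j\in X_{\e_j}$. If $E_{\e_j}(u_j)$ is bounded, then a subsequence converges in $L^1$ to an element of $\cC$. If $u_j\to\chi\in\cC$ in $L^1$, then $P(\chi)\le\liminf E_{\e_j}(u_j)$.
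\item[($\Gamma$2)] For each $\chi\in\cC$ there are $v_\e\in X_\e$, with $v_0=\chi$ and $|v_\e|\le1$, such that $\|v_\e-\chi\|\to0$ and $E_\e(v_\e)\to P(\chi)$ as $\e\to0$.
\item[($\Gamma$3)] For every $\e\ge0$, the operations $\vee$ and $\wedge$ are continuous on $X_\e$, and
\[
E_\e(u\vee v)+E_\e(u\wedge v)\le E_\e(u)+E_\e(v).
\]
For $\e=0$, equality holds when the two reduced boundaries meet in an $\cH^n$-null set.
\end{enumerate}

\subsection{Brakke flows and broken flows}\label{sec:flows}
Let $\cX$ be the space of pairs $s=(u,\mu)$, where $u\in L^1(M)$ and $\mu$ is a Radon measure on $M$. We give it the distance
\[
d\big((u,\mu),(u',\mu')\big)=\|u-u'\|+\sup_{\|\phi\|_{C^1}\le1}|\mu(\phi)-\mu'(\phi)|,
\]
and call $|s|=\mu(M)$ the \emph{mass}. For $u\in H^1$ we put $s_\e(u)=(u,\mu_{\e,u})$.

\begin{defi}
A pair $(\Omega,\mu)$ with $\Omega\in\cC$ is an \emph{integral state} if $\mu$ is the weight of an integral $n$-varifold whose multiplicity is odd $\cH^n$-a.e.\ on the reduced boundary $\partial^*\Omega$ and even a.e.\ elsewhere. It is a \emph{stationary state} if, in addition, this varifold is stationary.

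An \emph{eternal flow} is a family $s(t)=(\Omega_t,\mu_t)$, $t\in\R$, of bounded mass, such that $\mu_t$ is an integral Brakke flow \cite{Brakke}, $t\mapsto\Omega_t$ is continuous in $L^1$, and $s(t)$ is an integral state for a.e.\ $t$.
\end{defi}

The phase $\Omega_t$ prevents a multiplicity one hypersurface from vanishing suddenly, which Brakke's inequality alone would allow. We identify a generator $\Omega$ with the stationary state $(\Omega,\cH^n|_{\partial\Omega})$.

\begin{defi}
A \emph{broken flow} from $s_-$ to $s_+$ consists of the following data.
\begin{enumerate}
\item[(1)] A compact set $K$ of stationary states containing $s_-$ and $s_+$, such that each level $K_c=\{s\in K\mid |s|=c\}$ is connected and the set of masses $T=\{|s|\mid s\in K\}$ lies in $[|s_+|,|s_-|]$.
\item[(2)] For each bounded component $(a,b)$ of $\R\setminus T$, an eternal flow whose limit points lie in $K_b$ as $t\to-\infty$ and in $K_a$ as $t\to+\infty$.
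\end{enumerate}
\end{defi}

Broken flows can be concatenated. When $K$ is finite, a broken flow is a finite chain of eternal flows, each of which ends where the next begins.

\begin{lem}\label{isolated}
Let $g$ be bumpy. Each generator is isolated among stationary states. If there is a broken flow from a generator $\Omega$ to a different generator $\Omega'$, then $P(\Omega')<P(\Omega)$. Moreover, it has a first eternal flow, which converges to $\Omega$ as $t\to-\infty$, and a last one, which converges to $\Omega'$ as $t\to+\infty$.
\end{lem}

\begin{proof}
Let $s$ be a stationary state close to $\Omega$. If $\partial\Omega$ is empty, the varifold of $s$ vanishes by the monotonicity formula. Otherwise Allard's theorem \cite{Allard} makes it a small smooth minimal graph over $\partial\Omega$, which equals $\partial\Omega$ by nondegeneracy. In both cases the parity condition forces the phase of $s$ to be $\Omega$ or $\tau\Omega$, and closeness excludes $\tau\Omega$.

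Since the levels of $K$ are connected, the top level is $\{\Omega\}$ and the bottom level is $\{\Omega'\}$. Hence the two masses differ. Since $K$ is compact, both masses are isolated in $T$, and the adjacent gaps provide the two flows.
\end{proof}

We use the convergence theory of Ilmanen \cite{Ilmanen} and Soner \cite{Soner}, together with the integrality and parity theorems of Tonegawa \cite{Tonegawa} and Takasao-Tonegawa \cite{TT}. For the Riemannian setting, see \cite{PP} and \cite[Section 2.1]{ChenSn}.

\begin{thm}\label{brakke}
Let $\e_j\to0$ and $T_j\to\infty$. Let $v_j$ solve \eqref{PAC} on $M\times[-T_j,T_j]$ with $\e=\e_j$, $|v_j|\le1$ and $E_{\e_j}(v_j(t))\le L$. Along a subsequence, $s_{\e_j}(v_j(t))\to s(t)$ for every $t\in\R$, where $s(t)$ is an eternal flow.
\end{thm}

\begin{rmk}
If the mass of this limit is constant on $[t_1,t_2]$, with $t_1<t_2$, then $s(t)$ equals one fixed stationary state on $[t_1,t_2]$. Indeed, the energy drop $\delta_j=\frac1h\int_{t_1}^{t_2}\!\int\e_j|\partial_tv_j|^2$ tends to $0$. Let $G'=\sqrt{2W}/h$ and $\|\phi\|_{C^1}\le1$. By the Cauchy-Schwarz inequality, both $\mu_{\e_j,v_j(t)}(\phi)$ and $G(v_j(t))\in L^1$ vary by at most $\delta_j+\sqrt{2L(t_2-t_1)\delta_j}$ on $[t_1,t_2]$. So $s(t)$ is constant there. It is integral because it is so for a.e.\ $t$, and it is stationary by Brakke's inequality.
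\end{rmk}

\subsection{Critical points of bounded index}
In this subsection $3\le n+1\le7$ and $g$ is bumpy. By Sharp's compactness theorem \cite{Sharp}, there are only finitely many generators of bounded area and index. We quote three results.
\begin{enumerate}
\item[(A)] Critical points of $E_{\e_j}$, with $\e_j\to0$ and with bounded energy and index, subconverge in $\cX$ to a generator. That is, the limit interface is smooth and has multiplicity one. For $n+1=3$ this is \cite{ChodoshM}. By \cite{WW}, the proof extends to higher dimensions once stable entire solutions with bounded energy density are known to be one-dimensional. See \cite{FSS} for $n+1=4$ and \cite[Section 7]{LLW} for $n+1\le7$.
\item[(B)] If critical points $u_j$ converge with multiplicity one to a smooth hypersurface $\Sigma$, then for large $j$ we have $\ind\Sigma\le\ind u_j$ by \cite{Gaspar}, and $\ind u_j+\nul u_j\le\ind\Sigma+\nul\Sigma$ by \cite[Theorem 5.11]{ChodoshM}.
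\item[(C)] A nondegenerate minimal hypersurface that bounds is the multiplicity one limit of a family of critical points, defined for all small $\e$ \cite{PR,Pacard}. Any sequence of critical points that converges to it with multiplicity one eventually belongs to this family, up to sign \cite[Theorem 1.3]{GMN}.
\end{enumerate}
The two generators with empty boundary correspond to the constants $\pm1$. Together, these results give the following.

\begin{thm}\label{critical}
Let $N\ge0$, and let $L$ be different from the area of every generator. For small $\e$ there is a bijection $\Omega\mapsto u_{\e,\Omega}$ from the generators of index at most $N$ and area less than $L$ onto the critical points of $E_\e$ of index at most $N$ and energy at most $L$. Each $u_{\e,\Omega}$ is nondegenerate and has the same index as $\partial\Omega$. Moreover, $u_{\e,\tau\Omega}=-u_{\e,\Omega}$, and $s_\e(u_{\e,\Omega})\to\Omega$ in $\cX$ as $\e\to0$.
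\end{thm}

\subsection{Homology of sublevel sets}
A \emph{module} is a family $\{A^a\}_{a\in\R}$ of $\Z_2$-vector spaces with compatible structure maps $A^a\to A^b$ for $a\le b$. Two modules $A$ and $B$ are \emph{$\delta$-interleaved below $L$} if there are maps $A^a\to B^{a+\delta}$ and $B^a\to A^{a+\delta}$, for $a\le L$, which commute with the structure maps and whose composites, where defined, are the structure maps. Interleavings can be composed. Two functions at uniform distance at most $\delta$ have $\delta$-interleaved sublevel homology.

\begin{lem}\label{algebra}
Let $A$ and $B$ be modules that vanish for $a\le0$, with $A^a=\varinjlim_{b<a}A^b$ for all $a$. Assume that each $B^a$ is finite, and that there is a closed discrete set $S\subset\R$ such that $B^a\to B^b$ is an isomorphism whenever $[a,b)\cap S=\emptyset$. If $A$ and $B$ are $\delta$-interleaved below $L$ for all $\delta>0$ and all $L$, then they are isomorphic.
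\end{lem}

\begin{proof}
Let $a<b$ with $[a,b)\cap S=\emptyset$, and choose $c<a$ such that $B$ is constant on $(c,b]$. We show that $A^a\to A^b$ is an isomorphism. An element of $A^b$ comes from some $A^{b'}$ with $a\le b'<b$. For small $\delta$, the map $A^{b'}\to A^b$ factors through $B^{b'+\delta}\cong B^{a-\delta}$, so its image lies in the image of $A^a$. This proves surjectivity. An element of the kernel comes from some $x\in A^{a'}$, with $c<a'<a$, that dies in some $A^{b'}$, with $b'<b$. For small $\delta$ the image of $x$ in $B^{a'+\delta}\cong B^{b'+\delta}$ is zero. Hence $x$ dies in $A^{a'+2\delta}$, and so in $A^a$. This proves injectivity.

Thus $A$ and $B$ are constant on the same intervals. For given $L$, an interleaving with small $\delta$, evaluated at an interior point of each interval, gives an isomorphism of modules below $L$. There are only finitely many such isomorphisms for each $L$, so a diagonal argument gives one defined for all $a$.
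\end{proof}

\section{Heteroclinic orbits for a reduced flow}\label{sec:orbits}

The energy $E_\e$ has many critical points of high index, which may be degenerate and about which we know nothing. To count gradient lines in their presence, we use the saddle point reduction of Amann \cite{Amann}, as in \cite{CZ}, and then perturb in finite dimensions.

\begin{prop}\label{reduction}
Fix $\e>0$, $N\ge0$ and $L>0$ with $E_\e(0)>L+2$. Assume that the critical points of $E_\e$ of index at most $N$ and energy at most $L$ are nondegenerate and have energy less than $L$. Given $\theta\in(0,1)$ and $R>0$, there are a finite-dimensional vector space $V$, an odd $C^1$ embedding $\iota\colon V\to H^1$, a smooth even proper function $f\colon V\to\R$, and a Riemannian metric on $V$ invariant under $x\mapsto-x$, with the following properties.
\begin{enumerate}
\item[(i)] We have $|f-E_\e\circ\iota|<\theta$, and $\iota$ restricts to an equivariant homotopy equivalence $\{E_\e\circ\iota<a\}\to\{E_\e<a\}$ for every $a$.
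\item[(ii)] The number $L$ is a regular value of $f$, and $f$ is Morse-Smale on $\{f\le L\}$. Its critical points $x$ of index at most $N$ in this set are in equivariant bijection with the critical points $u$ of $E_\e$ of index at most $N$ and energy at most $L$. The bijection preserves the index, and $\|\iota x-u\|_{H^1}<\theta$.
\item[(iii)] If $x\colon\R\to\{f\le L\}$ solves $\dot x=-\grad f(x)$ and $t_0\in\R$, then there is a solution $v$ of \eqref{PAC} with $|v|\le1$ and $\|\iota x(t)-v(t)\|_{H^1}<\theta$ for $|t-t_0|\le R$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with a shadowing property.\medskip

\noindent\textbf{Claim.} There is $\rho>0$ with the following property. Let $u\colon\R\to H^1$ be a $C^1$ curve with $E_\e(u)\le L+1$, such that the error $\partial_tu-\Delta u+\e^{-2}W'(u)$ has norm at most $\rho$ in $L^2(M\times I)$ for every unit interval $I$. Then $u$ is approximated by solutions of \eqref{PAC} as in (iii).\medskip

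\noindent\emph{Proof of the claim.} Otherwise there are counterexamples $u_i$ with $\rho_i\to0$ and $t_0=0$. They are bounded in $L^\infty(\R;H^1)$, and $(\partial_t-\Delta)u_i$ is locally bounded in $L^2$. So they are locally bounded in $L^2_tH^2\cap H^1_tL^2$, and they subconverge in $L^2_{loc}(\R;H^1)$ to an eternal solution $v$ of \eqref{PAC}. Since $W'$ is Lipschitz, $(\partial_t-\Delta)(u_i-v)\to0$ locally in $L^2$. The energy estimate for the heat equation then gives $u_i\to v$ in $C_{loc}(\R;H^1)$. Finally, $m(t)=\int(v-1)_+^2$ is bounded on $\R$ and satisfies $m'\le-2c\e^{-2}m$, so $m\equiv0$. In the same way $v\ge-1$. This is a contradiction.\hfill$\diamond$\medskip

Let $\Lambda=\e^{-2}\sup|W''|$ and $\lambda\ge2\Lambda$. Let $V$ be the span of the eigenfunctions of $-\Delta$ with eigenvalue less than $\lambda$, and let $V^\perp$ be its $L^2$-orthogonal complement in $H^1$. For $x\in V$, the function $y\mapsto E_\e(x+y)$ is uniformly convex on $V^\perp$. Its minimizer $\psi(x)$ is odd in $x$, and it is $C^1$ by the implicit function theorem. Subtracting the Euler-Lagrange equations at $x$ and $x'$ and testing with $\psi(x)-\psi(x')$, we obtain
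\begin{equation}\label{lip}
\|\psi(x)-\psi(x')\|_{L^2}\le\frac{\Lambda}{\lambda-\Lambda}\|x-x'\|_{L^2}.
\end{equation}
Put $\iota x=x+\psi(x)$ and $F=E_\e\circ\iota$. Then $F$ is even and proper. It is $C^2$, because its differential at $x$ is the restriction to $V$ of the differential of $E_\e$ at $\iota x$. The map $\iota$ identifies the critical points of $F$ with those of $E_\e$. It preserves index and nullity, since the Hessian of $E_\e$ is positive definite on $V^\perp$. By convexity, the homotopy $x+y\mapsto x+(1-r)y+r\psi(x)$ does not increase the energy. This gives the second part of (i).

The set $\{F\le L+1\}$ is compact and does not contain $0$. Working on its quotient by $x\mapsto-x$, choose a smooth even $f$ that is $C^2$-close to $F$, is Morse on this set, and has $L$ as a regular value. Then choose an invariant metric, close to $\frac\e h\langle\cdot,\cdot\rangle_{L^2}$, for which $f$ is Morse-Smale on $\{f\le L\}$; see \cite{Smale,Schwarz}. If $f$ is close enough to $F$, each of its critical points in $\{f\le L\}$ lies near a critical point of $F$ in $\{F\le L\}$. Near a critical point of $F$ of index greater than $N$, every critical point of $f$ has index greater than $N$. The remaining critical points of $F$ are nondegenerate and finite in number. Near each of them there is exactly one critical point of $f$, and it has the same index. This proves (i) and (ii).

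Let $x(t)$ be as in (iii), and set $u=\iota x$. Since $\Delta u-\e^{-2}W'(u)$ lies in $V$, we have
\[
\partial_tu-\Delta u+\e^{-2}W'(u)=r(t)+\tfrac{d}{dt}\psi(x(t)),
\]
where $r$ is the difference between $-\grad f$ and the unperturbed negative gradient of $F$. The total decrease of $f$ gives $\int_\R\|\dot x\|_{L^2}^2\le2h(L+1)/\e$. By \eqref{lip}, we can therefore fix $\lambda$ so large that the last term has norm at most $\rho/2$ in $L^2(M\times\R)$. With $V$ now fixed, we take the perturbations so small that $\|r(t)\|_{L^2}\le\rho/2$. The claim gives (iii).
\end{proof}

\subsection{Convergence to broken flows}
The time that a gradient line spends near a given energy level may become infinite in the limit. These levels are exactly the ones at which the limit breaks.

\begin{prop}\label{limit}
Let $\e_j\to0$. Let $\sigma_j\colon\R\to\cX$ be continuous curves, and let $e_j\colon\R\to\R$ be continuous nonincreasing functions. Assume that:
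\begin{enumerate}
\item[(a)] the limits $\sigma_j(\pm\infty)$ exist, and they converge to $s_\pm$ as $j\to\infty$;
\item[(b)] $\sup_t\big|e_j(t)-|\sigma_j(t)|\big|\to0$;
\item[(c)] for each $t_0$ there is a solution $v$ of \eqref{PAC} with $\e=\e_j$ and $|v|\le1$, such that $d\big(\sigma_j(t),s_{\e_j}(v(t))\big)\le1/j$ for $|t-t_0|\le j$.
\end{enumerate}
Then there is a broken flow from $s_-$ to $s_+$.
\end{prop}

\begin{proof}
The masses are uniformly bounded by (a) and (b). By (c) and Theorem \ref{brakke}, for any times $t_j$, a subsequence of $\sigma_j(t_j+\cdot)$ converges pointwise to an eternal flow $s(t)$, with $|s(t)|=\lim e_j(t_j+t)$. In particular, the union of the images of the curves is precompact. We pass to a subsequence along which the closures of $\sigma_j(\R)$ converge in the Hausdorff distance to a compact set $\Gamma$.

For an open interval $I$ with rational endpoints, let $\ell_j(I)\in[0,\infty]$ be the length of the time interval $e_j^{-1}(I)$. We may assume that $\ell_j(I)$ converges in $[0,\infty]$ for every such $I$. Define
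\[
T=\{c\in\R\mid \ell_j(I)\to\infty\text{ for every such }I\ni c\},\qquad K=\{s\in\Gamma\mid|s|\in T\}.
\]
The set $T$ is closed, lies in $[|s_+|,|s_-|]$, and contains both endpoints. Hence $K$ is compact and contains $s_\pm$.

\emph{The levels of $K$ are connected.} We may assume that, for each $I$ meeting $T$, the closures of the connected sets $\sigma_j(e_j^{-1}(I))$ converge to a nonempty compact connected set $\Gamma_I$. By (b),
\[
\{s\in\Gamma\mid|s|\in I\}\subset\Gamma_I\subset\{s\in\Gamma\mid|s|\in\bar I\}.
\]
So for $c\in T$ we have $K_c=\bigcap_{I\ni c}\Gamma_I$. This is the intersection of a directed family of nonempty compact connected sets, so it is nonempty and connected.

\emph{The states in $K$ are stationary.} Let $s=\lim\sigma_j(t_j)\in K_c$, and let $s(t)$ be a limit flow centered at the times $t_j$. If $|s(-1)|>c>|s(1)|$, then $\ell_j(I)\le2$ along a subsequence for some $I\ni c$, which contradicts $c\in T$. So the mass is constant on $[-1,0]$ or on $[0,1]$. By the Remark after Theorem \ref{brakke}, $s=s(0)$ is a stationary state.

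\emph{Each gap is crossed by an eternal flow.} Let $(a,b)$ be a bounded component of $\R\setminus T$. Choose $t_j$ with $e_j(t_j)=(a+b)/2$, and let $s(t)$ be a limit flow centered at these times. Put $b'=\lim_{t\to-\infty}|s(t)|$. For every $I\ni b'$, the flow has mass in $I$ for an infinite time, so $b'\in T$ and therefore $b'\ge b$. If $|s(t)|>b$ for some $t<0$, then $\ell_j(I)\le|t|$ along a subsequence for some $I\ni b$, which is impossible. Thus $b'=b$. All the states $s(t)$ lie in $\Gamma$, so their limit points as $t\to-\infty$ lie in $K_b$. In the same way, their limit points as $t\to+\infty$ lie in $K_a$.
\end{proof}

\subsection{The Morse complex}
The last ingredient is the following comparison, which is proved in Section \ref{sec:top}.

\begin{thm}\label{comparison}
Let $(M^{n+1},g)$ be any closed connected Riemannian manifold with $n\ge2$. Fix $k$, $L$ and $\delta>0$. For all sufficiently small $\e>0$, the modules $H_k(\{E_\e<a\})$ and $H_k^a(\cC)$ are $\delta$-interleaved below $L$. So are the modules $H_k(\{E_\e<a\}/\pm)$ and $H_k^a(\cZ)$.
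\end{thm}

\begin{proof}[Proof of the Main Theorem]
Choose $L_j\uparrow\infty$, different from the area of every generator. Let $\mathcal G_j$ be the finite set of generators of index at most $j$ and area less than $L_j$. Choose $\e_j\downarrow0$ so small that Theorem \ref{critical} applies with $N=j$ and $L=L_j$, that $E_{\e_j}(0)>L_j+2$, and that every $\Omega\in\mathcal G_j$ satisfies
\[
E_{\e_j}(u_{\e_j,\Omega})<L_j,\qquad d\big(s_{\e_j}(u_{\e_j,\Omega}),\Omega\big)<1/j.
\]
Choose $\theta_j<1/j$ so small that $d(s_{\e_j}(u),s_{\e_j}(v))\le1/j$ whenever $E_{\e_j}(u)\le L_j+1$ and $\|u-v\|_{H^1}<\theta_j$. Apply Proposition \ref{reduction} with $\theta=\theta_j$ and $R=j$, to obtain $V_j$, $\iota_j$ and $f_j$.

Let $D_j$ be the differential of the mod $2$ Morse complex of $f_j$ on $\{f_j\le L_j\}$. It commutes with $x\mapsto-x$. In degrees at most $j$, this complex has basis $\mathcal G_j$, and the critical value attached to $\Omega$ is within $3/j$ of $P(\Omega)$. By classical Morse theory \cite{Schwarz}, the subcomplex spanned by the critical points in $\{f_j<a\}$ computes $H_*(\{f_j<a\})$ for $a\le L_j$, compatibly with inclusions. Its quotient computes $H_*(\{f_j<a\}/\pm)$.

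If $\Omega'$ appears in $D_j\Omega$, then $P(\Omega')\le P(\Omega)+6/j$. So for fixed $\Omega$, the chains $D_j\Omega$ range over a finite set. There are countably many generators. After passing to a diagonal subsequence, each sequence $D_j\Omega$ is therefore eventually constant, and we define $D\Omega$ to be its eventual value. Then $D^2=0$ and $D\tau=\tau D$.

Suppose that $\Omega'$ appears in $D\Omega$. For all large $j$ there is a gradient line $x_j$ of $f_j$ from the critical point attached to $\Omega$ to the one attached to $\Omega'$. The curves $\sigma_j=s_{\e_j}(\iota_jx_j)$ and the functions $e_j=f_j(x_j)$ satisfy the hypotheses of Proposition \ref{limit}, with $s_-=\Omega$ and $s_+=\Omega'$. So there is a broken flow from $\Omega$ to $\Omega'$, and $P(\Omega')<P(\Omega)$ by Lemma \ref{isolated}. This proves (i), and it shows that each $C^a$ is a subcomplex.

To prove (ii), fix $k$, $L$ and $\delta$. For large $j$, we have $D=D_j$ on all generators of index at most $k+1$ and area at most $L+1$. Consider the modules
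\[
H_k(C^a),\qquad H_k(\{f_j<a\}),\qquad H_k(\{E_{\e_j}<a\}),\qquad H_k^a(\cC).
\]
The first two are $3/j$-interleaved, by comparison of the two filtrations. The middle two are $\theta_j$-interleaved, by Proposition \ref{reduction}(i). The last two are interleaved with an error that tends to $0$, by Theorem \ref{comparison}. Hence $H_k(C^a)$ and $H_k^a(\cC)$ are $\delta$-interleaved below $L$. Lemma \ref{algebra} applies, with $S$ the set of areas of generators of index at most $k+1$, and gives the first isomorphism. The same argument for the quotients gives the second.

Finally, let $\varphi\colon M\to(0,1)$ be a Morse function. The homotopy $\Omega\mapsto\Omega\cap\{\varphi<t\}$ contracts $\cC$ and raises the perimeter by at most $\sup_t\cH^n(\{\varphi=t\})<\infty$. So $H_*(C)=\varinjlim_aH^a_*(\cC)$ is the homology of a point. Consider the exact sequence
\begin{equation}\label{gysin}
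0\longrightarrow C/\tau\xrightarrow{\ 1+\tau\ }C\longrightarrow C/\tau\longrightarrow0 .
\end{equation}
Since $\tau$ acts trivially on $H_0(C)=\Z_2$, we get $H_0(C/\tau)=\Z_2$, and the connecting maps $H_k(C/\tau)\to H_{k-1}(C/\tau)$ are isomorphisms for all $k\ge1$.
\end{proof}

\section{Topological argument}\label{sec:top}

In this section we prove Theorem \ref{comparison}. The main point is that small $L^1$-balls in $X_\e$ can be contracted at a small cost in energy, uniformly in $\e\ge0$. This plays the role of the interpolation theorems of Almgren-Pitts theory \cite{Pitts}. The use of unions and intersections is in the spirit of the nested sweepouts of Chambers and Liokumovich \cite{CL}. The passage from uniform local contractibility to homology is a standard argument in controlled topology \cite{Petersen}.

We first need a sweepout that is in general position with respect to a given set.

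\begin{lem}\label{sweep}
Let $\chi\in\cC$ and $\delta>0$. For all small $\e\ge0$ there is a continuous path $t\in[0,1]\mapsto w_{\e,t}\in X_\e$ from $-1$ to $1$, with $|w_{\e,t}|\le1$, such that:
\begin{enumerate}
\item[(i)] $P(\chi\vee w_{0,t})+P(\chi\wedge w_{0,t})=P(\chi)+P(w_{0,t})$ for every $t$;
\item[(ii)] as $(\e,t)\to(0,t_0)$, we have $\|w_{\e,t}-w_{0,t_0}\|\to0$ and $\limsup E_\e(w_{\e,t})\le P(w_{0,t_0})+\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $M$ in a Euclidean space. Almost every linear function restricts to a Morse function $\varphi$ on $M$. By Fubini's theorem, we may also assume that the tangential gradient of $\varphi$ along the reduced boundary of $\chi$ is nonzero $\cH^n$-a.e. This tangential gradient vanishes a.e.\ on each level set of $\varphi$. So every level set meets the reduced boundary in an $\cH^n$-null set. Normalize $\varphi$ to take values in $[\frac13,\frac23]$, and let $w_{0,t}$ be the set $\{\varphi<t\}$. Then (i) follows from ($\Gamma$3).

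Let $m_r=|\nabla\varphi|^{-1}\cH^n|_{\{\varphi=r\}}$. In a Morse chart around a critical point, $m_r(B_\rho)\le C\rho^{n-1}$ uniformly in $r$. Since $n\ge2$, the measures $m_r$ have bounded mass and depend weakly continuously on $r$. In particular $P(w_{0,t})=\int|\nabla\varphi|\,dm_t$ is continuous in $t$.

Fix $\kappa>0$. Choose a smooth $q\colon\R\to[-1,1]$, equal to $\pm1$ near $\pm\infty$, such that $p=\frac12q'^2+W(q)$ satisfies $\int_\R p\le(1+\kappa)h$. For $\e>0$ define
\[
w_{\e,t}=q(z),\qquad z=\frac{t-\varphi}{\e\beta},\qquad\beta=\sqrt{|\nabla\varphi|^2+\kappa^2}.
\]
For small $\e$ this is a path from $-1$ to $1$, and the $L^1$ convergence in (ii) is clear. Where $p(z)\neq0$, we have $|\nabla z|\le\e^{-1}+C_\kappa$. The coarea formula then gives
\[
E_\e(w_{\e,t})\le\frac{(1+C_\kappa\e)^2}{h}\int_\R\int_M p(r/\beta)\,dm_{t-\e r}\,dr .
\]
As $(\e,t)\to(0,t_0)$, the right side tends to
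\[
\frac1h\Big(\int_\R p\Big)\int_M\beta\,dm_{t_0}\le(1+\kappa)\big(P(w_{0,t_0})+\kappa\,m_{t_0}(M)\big).
\]
A small choice of $\kappa$ gives (ii).
\end{proof}

\begin{lem}\label{contract}
Let $\chi\in\cC$ and $\delta>0$. There are $r,\e_0>0$ with the following property. For every $\e\in[0,\e_0]$, the inclusion of $\{u\in X_\e\mid\|u-\chi\|<r\}$ in $X_\e$ is homotopic to a constant map through maps $\Phi_s$ satisfying
\[
E_\e(\Phi_su)\le E_\e(u)+\delta,\qquad\|\Phi_su-\chi\|<\delta .
\]
\end{lem}

\begin{proof}
Let $v_\e$ be given by ($\Gamma$2), and let $w_{\e,t}$ be given by Lemma \ref{sweep} with $\delta/4$ in place of $\delta$. We claim that, if $r$ and $\e_0$ are small, then
\begin{equation}\label{trunc}
E_\e\big(u\wedge(v_\e\vee w_{\e,t})\big)\le E_\e(u)+\tfrac\delta2,\qquad
E_\e\big(u\vee(v_\e\wedge w_{\e,t})\big)\le E_\e(u)+\tfrac\delta2
\end{equation}
for all $\e\in[0,\e_0]$, all $t$, and all $u\in X_\e$ with $\|u-\chi\|<2r$.

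Suppose that the first inequality fails along sequences $\e_j\to0$, $t_j\to t$ and $u_j\to\chi$. Write $v_j=v_{\e_j}$, $w_j=w_{\e_j,t_j}$, $y_j=v_j\vee w_j$ and $w=w_{0,t}$. By ($\Gamma$3),
\[
\tfrac\delta2<E_{\e_j}(u_j\wedge y_j)-E_{\e_j}(u_j)\le E_{\e_j}(y_j)-E_{\e_j}(u_j\vee y_j).
\]
Since $u_j\vee y_j\to\chi\vee w$, ($\Gamma$1) gives $\liminf E_{\e_j}(u_j\vee y_j)\ge P(\chi\vee w)$. On the other hand, ($\Gamma$1)--($\Gamma$3) and Lemma \ref{sweep} give
\begin{align*}
\limsup E_{\e_j}(y_j)&\le\limsup\big(E_{\e_j}(v_j)+E_{\e_j}(w_j)-E_{\e_j}(v_j\wedge w_j)\big)\\
&\le P(\chi)+P(w)+\tfrac\delta4-P(\chi\wedge w)=P(\chi\vee w)+\tfrac\delta4 .
\end{align*}
This is a contradiction. The second inequality in \eqref{trunc} follows by exchanging $\vee$ and $\wedge$.

Decrease $r$ and $\e_0$ so that $2r<\delta$ and $\|v_\e-\chi\|<r$. The homotopy has three stages. First we move $u$ linearly to its truncation $\bar u=(u\wedge1)\vee(-1)$. This increases neither the energy nor the distance to $\chi$. Next we follow $\bar u\wedge(v_\e\vee w_{\e,t})$ as $t$ goes from $1$ to $0$, which leads from $\bar u$ to $u'=\bar u\wedge v_\e$. Finally we follow $u'\vee(v_\e\wedge w_{\e,t})$ as $t$ goes from $0$ to $1$, which leads from $u'$ to $v_\e$. In the last two stages every function lies pointwise between $\bar u$ and $v_\e$, and hence within distance $2r$ of $\chi$. The energy bound follows from \eqref{trunc}.
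\end{proof}

From now on, $Q$ denotes a finite simplicial complex with a free simplicial involution. A map $Q\to X_\e$ is \emph{odd} if it carries this involution to $u\mapsto-u$. Diameters and distances refer to the $L^1$ norm.

\begin{lem}\label{extend}
Given $m$, $L$ and $\delta>0$, there are $\eta,\e_0>0$ such that the following holds for all $\e\in[0,\e_0]$ and $a\le L$. Let $\dim Q\le m$, and let $Q'$ be an invariant subcomplex containing all the vertices. Let $\phi\colon Q'\to\{E_\e\le a\}$ be odd and continuous, with $\operatorname{diam}\phi(\sigma\cap Q')<\eta$ for every simplex $\sigma$ of $Q$. Then $\phi$ extends to an odd continuous map $Q\to\{E_\e\le a+\delta\}$ with $\operatorname{diam}\phi(\sigma)<\delta$ for every $\sigma$.
\end{lem}

\begin{proof}
Let $\delta'>0$. For each $\chi$ in the compact set $\{P\le L+1\}$, let $r_\chi$ be given by Lemma \ref{contract} with $\delta'/3$ in place of $\delta$. Cover this set by finitely many balls $B(\chi,r_\chi/3)$, and let $\eta(\delta')$ be the smallest of their radii. By ($\Gamma$1), for small $\e$ every point of $\{E_\e\le L+1\}$ is within $\eta(\delta')$ of $\{P\le L+1\}$. So every subset of $\{E_\e\le L+1\}$ of diameter less than $\eta(\delta')$ lies in one of the balls $B(\chi,r_\chi)$. Consequently, for small $\e$ and $a'\le L+1$, every map of a sphere into $\{E_\e\le a'\}$ of diameter less than $\eta(\delta')$ extends to a map of the disk into $\{E_\e\le a'+\delta'\}$ of diameter less than $\delta'$.

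Choose $\delta_m>\dots>\delta_0>0$, in this order, with $3\sum\delta_i<\min\{\delta,1\}$ and $3\delta_{i-1}\le\eta(\delta_i)$. Put $\eta=\delta_0$. We extend $\phi$ over the skeleta of $Q$ in turn, choosing the extension on one simplex of each pair and defining it on the other by oddness. Before step $i$, the part of each simplex on which $\phi$ is defined has an image of diameter less than $3\delta_{i-1}$. So the extension over the $i$-simplices is possible, with diameter less than $\delta_i$ and at an energy cost of at most $\delta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
We consider complexes $Q$ of dimension at most $k+1$ and levels $b\le L+2\delta$. We take $\e_0$ so small that $0$ lies in none of the sublevel sets involved. Lemma \ref{extend} has two consequences.

\emph{Close maps are homotopic.} There is $\eta>0$ such that, for all small $\e\ge0$, two odd maps $Q\to\{E_\e\le b\}$ at uniform distance less than $\eta$ are equivariantly homotopic in $\{E_\e\le b+\delta/2\}$. To see this, subdivide $Q$ finely, triangulate $Q\times[0,1]$ equivariantly with no new vertices, and apply Lemma \ref{extend} with $Q'=Q\times\{0,1\}$.

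\emph{Maps can be transferred.} If $\e_0$ is small and $\e,\e'\in[0,\e_0]$, then every odd map $\phi\colon Q\to\{E_\e\le b\}$ is at uniform distance less than $\eta/2$ from an odd map $\phi'\colon Q\to\{E_{\e'}\le b+\delta/2\}$. We call $\phi'$ a \emph{transfer} of $\phi$. Indeed, fix $\eta'>0$. By ($\Gamma$1), ($\Gamma$2) and an argument by contradiction, for small $\e_0$ every $u$ with $E_\e(u)\le L+2\delta$ is within $\eta'$ of some $u'\in X_{\e'}$ with $E_{\e'}(u')\le E_\e(u)+\eta'$. Make this replacement, equivariantly, at the vertices of a fine subdivision of $Q$. If $\eta'$ is small enough, Lemma \ref{extend} extends the result to a transfer.

Every class in $H_k(\{E_\e\le b\})$ has the form $\phi_*z$, for some odd map $\phi\colon Q\to\{E_\e\le b\}$ and some $z\in H_k(Q)$. Every relation between such classes already holds in a larger complex of dimension at most $k+1$. Define
\[
\alpha\colon H_k(\{E_\e\le b\})\to H_k(\{E_{\e'}\le b+\delta\}),\qquad\alpha(\phi_*z)=\phi'_*z .
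\]
Two transfers of $\phi$ are at distance less than $\eta$, so they are homotopic in $\{E_{\e'}\le b+\delta\}$. The restriction of a transfer to a subcomplex is a transfer. Hence $\alpha$ is well defined and linear, and it commutes with inclusions. If $\phi''$ is a transfer of $\phi'$ back to $X_\e$, then $\phi''$ is within $\eta$ of $\phi$, so the two are homotopic in $\{E_\e\le b+2\delta\}$. Thus the composite of the maps in the two directions is induced by inclusion.

Taking one of $\e,\e'$ equal to $0$ and passing to the direct limit over $b<a$, we obtain the first interleaving. All maps and homotopies above are equivariant. So the same argument, with $z\in H_k(Q/\pm)$, gives the second.
\end{proof}

\section{Applications}\label{sec:app}

Let $\lambda\in H^1(\cZ)$ be the class of the double cover $\cC\to\cZ$. We define the $k$-width $\omega_k$ as the infimum of those $a$ for which $\lambda^k$ does not vanish on $H_k^a(\cZ)$. Since transfers are odd maps, $\omega_k$ is the limit as $\e\to0$ of the corresponding min-max values of $E_\e$. By \cite{Dey}, it therefore agrees with the usual width, and in particular it is finite.

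\begin{proof}[Proof of Corollary \ref{cor1}]
By the Main Theorem, $\varinjlim_aH_k^a(\cZ)=\Z_2$, and $\lambda^k$ detects its nonzero element. So $\omega_k$ is the least number such that the nonzero class of $H_k(C/\tau)$ is represented by a cycle whose terms all have area at most $\omega_k$. Choose such a cycle with the fewest terms. Lift it to $x_k\in C_k$ by choosing one side of each hypersurface.

Some term $\Omega$ of $x_k$ has $P(\Omega)=\omega_k$. If $D\Omega=0$, then $\Omega$ is a boundary, because $H_k(C)=0$. It could then be removed from the cycle, against our choice. So $D\Omega\ne0$, and this proves (i).

By \eqref{gysin}, we can write $Dx_k=(1+\tau)x_{k-1}$, where $x_{k-1}$ is a lift of a cycle representing the nonzero class of $H_{k-1}(C/\tau)$. Continuing in this way, we obtain nonzero chains $x_k,\dots,x_0$ such that each term of $x_{j-1}$ appears in $D\Omega$ for some term $\Omega$ of $x_j$. Start from a term $\Omega_0$ of $x_0$, choose $\Omega_1,\dots,\Omega_k$ accordingly, and concatenate the broken flows. This proves (ii).

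For (iii), let $\Omega$ be a generator with $D\Omega=0$. If its index is positive, then $\Omega$ is a boundary. If its index is zero, then $\Omega+\tau\Omega$ is a boundary. In both cases $\Omega$ appears in $D\Omega'$ for some generator $\Omega'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We use White's theorem \cite{WhiteCurrents} that being a mod $2$ cycle is preserved under limits of stationary integral varifolds and of integral Brakke flows.

Let $Y$ be a nonzero stationary integral varifold in the round $S^3$ that is a mod $2$ cycle and has mass less than $8\pi$. By the monotonicity formula for the cone over $Y$, its density is everywhere less than $2$. Each tangent cone is then the cone over a geodesic network whose vertices have even valence less than $4$. Such a network is a single great circle. By Allard's theorem, $Y$ is smooth and has multiplicity one; compare \cite[Lemma 5.8]{ChoiM}.

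Fix $a<8\pi$, and let $g_i$ converge smoothly to the round metric. By the above and by Allard's theorem, nonzero stationary states of $g_i$ with mass at most $a$ subconverge smoothly, with multiplicity one, to minimal surfaces of the round sphere. So for a bumpy metric close to the round one, all stationary states of mass at most $a$ are generators. They form a compact set, which is discrete by Lemma \ref{isolated} and hence finite. This proves (i).

For (ii), recall that every embedded minimal surface of the round $S^3$ other than an equator has area at least $2\pi^2$, with equality only for Clifford tori \cite{MNWillmore}. An equator has index $1$ and nullity $3$. A Clifford torus has index $5$ and nullity $4$, and all its Jacobi fields come from rotations. So the minimal surfaces close to a Clifford torus are Clifford tori. By the compactness above, there is $\gamma>0$ such that no minimal surface has area in $(2\pi^2,2\pi^2+2\gamma]$.

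Chu and Li \cite{ChuLi} proved that $\omega_{13}<8\pi$ for the round metric. Fix $a\in(\omega_{10},8\pi)$, and choose bumpy metrics $g_i$ converging to the round one. For large $i$, Corollary \ref{cor1}(ii) and part (i) give a finite chain of eternal flows in $g_i$, of mass at most $a$, from a surface of index $10$ to a surface of index $5$. Along a subsequence, these two surfaces converge smoothly. The limit of the first has index plus nullity at least $10$. So it is neither an equator nor a Clifford torus, and its area exceeds $2\pi^2+2\gamma$. The limit of the second has index at most $5$ and index plus nullity at least $5$. So it is a Clifford torus, by Urbano's theorem \cite{Urbano}.

For large $i$, no stationary state of $g_i$ has mass $2\pi^2+\gamma$. Hence the mass of one flow in the chain crosses this value, and we translate time so that it does so at $t=0$. By Brakke's compactness theorem, these flows subconverge to an eternal integral Brakke flow in the round sphere, which is cyclic mod $2$. Its mass lies in $[2\pi^2+\gamma,a]$ for $t<0$ and in $[2\pi^2,2\pi^2+\gamma]$ for $t>0$.

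The limit points of this flow as $t\to\pm\infty$ are stationary mod $2$ cycles of mass less than $8\pi$, so they are smooth and have multiplicity one. By Brakke's regularity theorem the flow is smooth for large $|t|$, and by the \L ojasiewicz-Simon inequality \cite{Simon} the two limits are unique. The forward limit has area in $[2\pi^2,2\pi^2+\gamma]$, so it is a Clifford torus. The backward limit has area greater than $2\pi^2$. By the theorems of Almgren \cite{Almgren} and Brendle \cite{Brendle}, it is neither a sphere nor a torus.
\end{proof}

\end{document}
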